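\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\sv}{\mathsf{s}}
\newcommand{\ed}{\mathsf{a}}
\newcommand{\vv}{\mathsf{v}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\LG}{\mathcal{L}_\Gamma}
\newcommand{\I}{\mathrm{I}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
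\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Explicit spectral gaps for Anosov subgroups]{Explicit spectral gaps and prime orbit theorems for hyperconvex Anosov subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an Anosov subgroup whose Jordan projections are measured by a positive linear form $\psi$ with a hyperconvex leading root $\alpha$, such as a fundamental weight on a Hitchin subgroup. We prove that the real parts of the high frequency zeros of the Selberg zeta function are asymptotically at most the critical exponent of $\psi+\mm\alpha$, where $\mm$ is the minimum of $\psi/\alpha$ on the limit cone. This holds uniformly over finite index subgroups. For Hitchin subgroups, it gives an essential spectral gap depending only on the dimension and the entropy. We also obtain a prime orbit theorem with an explicit error term. The proof is based on a sharp weighted fractal uncertainty principle.
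\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The error term in a prime orbit theorem is governed by the zeros of a zeta function. For a closed hyperbolic surface, Selberg's trace formula places all but finitely many zeros with positive real part on the line $\Re(s)=\frac12$, and Huber \cite{Hub61} deduced the error term $O(e^{3T/4})$. For convex cocompact manifolds, Naud \cite{Nau05} and Stoyanov \cite{Sto11} obtained a zero-free strip by Dolgopyat's method \cite{Dol98}. In higher rank, Sambarino \cite{Sam14} proved prime orbit theorems, and power saving error terms were obtained by Pollicott--Sharp \cite{PS24} for certain Hitchin subgroups, by Delarue--Monclair--Sanders \cite{DMS24} for irreducible projective Anosov subgroups, and by Chow--Sarkar \cite{CS24} for Zariski dense Anosov subgroups.

The strips in these works have a width which depends on the group through the constants in Dolgopyat's method. Chow and Sarkar asked how the essential spectral gap depends on the linear form, on the limit set and the limit cone, and on deformations of the group. In this paper we prove a gap with the following two features:
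\begin{itemize}
\item it is given by a formula involving only the limit cone and a critical exponent;
\item it is the same for all finite index subgroups.
\end{itemize}

We begin with the setting. Let $G$ be a connected semisimple real algebraic group with closed positive Weyl chamber $\mathfrak a^+\subset\mathfrak a$, set of simple roots $\Pi$, and Cartan and Jordan projections $\mu,\lambda:G\to\mathfrak a^+$. Fix a nonempty subset $\Theta\subset\Pi$ and a $\Theta$-Anosov subgroup $\Gamma<G$ isomorphic to a nonabelian free group or to the fundamental group of a closed orientable hyperbolic surface. We do not assume Zariski density. The \emph{limit cone} $\LG$ is the asymptotic cone of $\mu(\Gamma)$. We call $\phi\in\mathfrak a^*$ \emph{positive} if it is positive on $\LG-\{0\}$, and then we denote by $\delta_\phi$ the abscissa of convergence of $\sum_{\gamma\in\Gamma}e^{-s\phi(\mu(\gamma))}$.

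For each $\beta\in\Theta$, fix an irreducible proximal representation $\rho_\beta:G\to\PSL(V_\beta)$ whose highest weight $\chi_\beta$ is a positive multiple of the fundamental weight of $\beta$. We consider positive linear forms
\[
\psi=\sum_{\beta\in\Theta}t_\beta\chi_\beta,\qquad t_\beta\in\R .
\]
We call a representation $\Gamma\to\PSL_d(\R)$ \emph{hyperconvex} if it and its dual are $(1,1,2)$-hyperconvex in the sense of Pozzetti--Sambarino--Wienhard \cite{PSW21} (see Subsection~\ref{ss:coords}).

\begin{definition}[Leading root]
A root $\alpha\in\Theta$ is a \emph{leading root} for $\psi$ if $t_\alpha\ne0$, the representation $\rho_\alpha|_\Gamma$ is hyperconvex, and $\beta>\alpha$ on $\LG-\{0\}$ for every other $\beta\in\Theta$ with $t_\beta\neq0$.
\end{definition}

The last condition is vacuous for $\psi=\chi_\alpha$. Examples include every fundamental weight on a Hitchin subgroup of $\PSL_d(\R)$ \cite[Proposition 9.2]{ZZ19}, and the first $p-2$ fundamental weights on a $\Theta$-positive subgroup of $\SO(p,q)$ \cite[Theorem 10.3]{PSW23}. For a self-joining of two Fuchsian Schottky groups, one of which strictly dominates the other, every positive $\psi$ has a leading root.

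\subsection{Essential spectral gap and effective prime orbit theorem}
Let $\mathcal P$ be the set of primitive conjugacy classes of $\Gamma$. For $\Re(s)>\delta_\psi$, the reciprocal of the Ruelle zeta function and the Selberg zeta function are
\[
R_{\Gamma}(s)=\prod_{[\gamma]\in\mathcal P}\bigl(1-e^{-s\psi(\lambda(\gamma))}\bigr),\qquad Z_{\Gamma}(s)=\prod_{k\ge0}R_\Gamma(s+k).
\]
In our setting they extend holomorphically to $\Re(s)>0$ (Lemma~\ref{lem:det}; see \cite{PS24,DMS24,GLW26} for meromorphic extensions to $\C$). Define
\[
\mm:=\min_{v\in\LG-\{0\}}\frac{\psi(v)}{\alpha(v)},\qquad \sigma_\psi:=\delta_{\psi+\mm\alpha}.
\]

\begin{theorem}\label{thm:gap}
Let $\psi$ be a positive linear form with leading root $\alpha$. For all $\sigma_0>\sigma_\psi$, there exists $b_0>0$ such that for every finite index subgroup $\Gamma'<\Gamma$, the functions $R_{\Gamma'}$ and $Z_{\Gamma'}$ have no zeros with
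\[
\Re(s)\ge\sigma_0,\qquad|\Im(s)|\ge b_0 .
\]
In particular, each of them has only finitely many zeros with $\Re(s)\geq\sigma_0$.
\end{theorem}

In terms of Quint's growth indicator $\psi_\Gamma$ \cite{Qui02}, the number $\sigma_\psi$ is the maximum of $\psi_\Gamma/(\psi+\mm\alpha)$ on $\LG-\{0\}$. It varies continuously among forms with the same leading root. The inequality $\mm\alpha\le\psi$ on $\LG$ and H\"older's inequality give
\begin{equation}\label{eq:bounds}
\frac{\delta_\psi}{2}\le\sigma_\psi\le\frac{\delta_\psi\delta_\alpha}{\delta_\alpha+\mm\delta_\psi}<\delta_\psi .
\end{equation}
Moreover, $\delta_\alpha$ is the Hausdorff dimension of the limit set in $\bP(V_\alpha)$, and $\delta_\alpha\le1$ \cite[Theorem A]{PSW21}. For $G=\PSL_d(\R)$, the form $\chi_k(v)=v_1+\dots+v_k$ is at least $\frac{k(d-k)}{d}(v_k-v_{k+1})$ on $\mathfrak a^+$. We thus obtain a gap which is uniform over the whole Hitchin component once the entropy is given.

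\begin{corollary}
Let $\Gamma<\PSL_d(\R)$ be a Hitchin subgroup, $\psi=\chi_k$ for some $1\le k<d$, and $\delta=\delta_\psi$. For all $\epsilon>0$, the function $Z_\Gamma$ has only finitely many zeros with
\[
\Re(s)\ge\frac{\delta}{1+\frac{k(d-k)}{d}\delta}+\epsilon .
\]
\end{corollary}

Theorem~\ref{thm:gap} also yields the following prime orbit theorem. On the Fuchsian locus of a Hitchin component, its exponent is Huber's $\frac34\delta_\psi$.

\begin{theorem}\label{thm:pot}
Let $\psi$ be a positive linear form with leading root $\alpha$, and set
\[
\tau_\psi:=\frac{\delta_\alpha\delta_\psi+\sigma_\psi}{1+\delta_\alpha}\le\frac{\delta_\psi+\sigma_\psi}2 .
\]
Let $s_1,\dots,s_J$ be the zeros of $R_\Gamma$ with real part greater than $\tau_\psi$, repeated according to multiplicity. For all $\epsilon>0$ and $T\geq1$, we have
\[
\#\{[\gamma]\in\mathcal P:\psi(\lambda(\gamma))\le T\}=\sum_{j=1}^J\int_1^T\frac{e^{s_jt}}{t}\,dt+O_\epsilon\bigl(e^{(\tau_\psi+\epsilon)T}\bigr).
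\]
\end{theorem}

If $\psi$ and $\alpha$ are proportional on $\LG$, then $\sigma_\psi=\delta_\psi/2$. For closed hyperbolic surfaces this value is attained, so the formula cannot be lowered in general. For convex cocompact surfaces it is the value predicted by Jakobson--Naud \cite{JN12}, and Theorem~\ref{thm:gap} contains the upper bound in their prediction; see \cite{DZa16,BD17,BD18,CD26,Soa26} for work on that case. Our subject is higher rank, where $\psi$ determines the weights and a different form $\alpha$ determines the relevant scales. For contact Anosov flows, explicit bounds in terms of extremal Birkhoff averages follow from the band structure of Faure--Tsujii \cite{FT13}.

\begin{remark}
We leave two questions open. First, we do not treat forms whose contributing roots cross on the limit cone, such as the Hilbert length on a general convex projective surface. Second, we do not know whether $\sigma_\psi$ is optimal when $\psi/\alpha$ is not constant on $\LG-\{0\}$.
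\end{remark}

\subsection{On the proof of Theorem \ref{thm:gap}}
As in \cite{DZa16,BD17,DZw20}, we reduce the gap to a fractal uncertainty principle. Hyperconvexity gives real affine coordinates $u$ and $v$ on pasts and futures in which the transfer operator at high frequency is modeled by matrices $W(y)W(x)e^{i\Lambda u(x)v(y)}$. The key result, Theorem~\ref{thm:fup}, says that the operator norm of such a matrix is essentially bounded by the Euclidean norms of its rows and columns, as it would be for random phases. The condition that these norms decay is $\Re(s)>\sigma_\psi$.

We prove Theorem~\ref{thm:fup} by self-improvement, in the spirit of Hochman \cite{Hoc14} and Shmerkin \cite{Shm19}. The matrices factor into matrices of the same kind at smaller scales, as for the discrete Cantor sets of Dyatlov--Jin \cite{DJ17}. We measure them in a real interpolation norm which is nearly submultiplicative under this factorization. If that norm grows exponentially, then the growth rate drops for all $\Lambda$ outside a thin set. The frequencies of the factors are values of the cocycle associated to $\alpha$, so it remains to prove that few trajectories keep this cocycle in thin sets. That is Proposition~\ref{prop:thin}, which takes the place of the local non-integrability condition. Its proof combines an algebraic hull argument, the near independence of long blocks of a stationary process (cf.\ \cite{Aus22}), and $L^2$-flattening (cf.\ \cite{RS20,BKS24}).

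\subsection{Organization of the paper}
Section~\ref{s:coding} introduces the coding and the affine coordinates. In Section~\ref{s:transfer} we state Theorem~\ref{thm:fup} and derive Theorems~\ref{thm:gap} and~\ref{thm:pot} from it. Section~\ref{s:thin} is devoted to Proposition~\ref{prop:thin}, and Section~\ref{s:fup} to the proof of Theorem~\ref{thm:fup}.

\section{Anosov subgroups and their codings}\label{s:coding}

Throughout, implied constants may depend on $\Gamma$ and $\psi$. We write $\sv_1\ge\sv_2\ge\cdots$ for singular values, and choose Euclidean norms on the spaces $V_\beta$ such that $\log\sv_1\circ\rho_\beta=\chi_\beta\circ\mu$ and $\log(\sv_1/\sv_2)\circ\rho_\beta=\beta\circ\mu$. Matrices are taken up to sign, and we usually omit $\rho_\beta$ from the notation.

\subsection{Symbolic dynamics}
There is a finite directed graph, in which every vertex has incoming and outgoing edges, whose edges $\ed$ are labeled by generators $g_\ed\in\Gamma$ with the following properties. For a path $w=\ed_1\cdots\ed_n$, write $|w|=n$ and $g_w=g_{\ed_1}\cdots g_{\ed_n}$.
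\begin{enumerate}
\item[(C1)] The word length of $g_w$ is $|w|$.
\item[(C2)] Each element of $\Gamma$ equals $g_w$ for $O(1)$ paths $w$.
\item[(C3)] After deleting finitely many elements on each side, $w\mapsto[g_w]$ is a bijection from primitive closed paths up to rotation onto $\mathcal P$.
\end{enumerate}
For free groups, use reduced words. For surface groups, use the Bowen--Series coding \cite{BS79,Ser86}; see also \cite[\S\,2]{BuS10} and \cite{PV22}.

A \emph{past} $p$ is a left-infinite path and a \emph{future} $q$ is a right-infinite path. We write concatenations only when they are paths. Define $q_+\in\partial\Gamma$ as the limit of $g_w$ over prefixes $w$ of $q$, and $p_-\in\partial\Gamma$ as the limit of $g_w^{-1}$ over suffixes $w$ of $p$. Then $(wq)_+=g_wq_+$ and $(pw)_-=g_w^{-1}p_-$. By (C1), the distance between $p_-$ and $q_+$ is bounded below whenever $pq$ is a path. We set
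\[
A(w):=\alpha(\mu(g_w)),\qquad\psi(w):=\psi(\mu(g_w)),
\]
and we say that $w$ has \emph{level $n$} if $A(w)=n+O(1)$. Only finitely many different implied constants will occur in this definition.

\subsection{Domination}
A representation $\Gamma\to\PSL_d(\R)$ is \emph{$k$-Anosov} if $\sv_{k+1}/\sv_k$ decays exponentially in the word length. It then has equivariant transverse H\"older boundary maps $\zeta^k$ and $\zeta^{d-k}$. We use the following standard estimates \cite{BPS19}.
\begin{enumerate}
\item[(D1)] Suppose that $k=1$. If $z\in\partial\Gamma$ is at distance $\gg1$ from $g^{-1}$ in $\Gamma\cup\partial\Gamma$, then $\|ge\|\asymp\sv_1(g)\|e\|$ for $e\in\zeta^1(z)$, and the derivative of $g$ on a complex neighborhood of $\zeta^1(z)$ of uniform size is $O(\sv_2(g)/\sv_1(g))$. The dual statement holds for covectors. This applies to $g=g_w$ and the endpoints of any path $pwq$.
\item[(D2)] If a covector $\phi$ vanishes on $\zeta^k((wq)_+)$, then $\|\phi g_w\|\ll\sv_{k+1}(g_w)\|\phi\|$.
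\end{enumerate}
Apply (D1) to each $\rho_\beta$, and to $\wedge^2\rho_\alpha$, which is $1$-Anosov or one-dimensional by hyperconvexity. We find that $A$ and $\psi$ are additive under concatenation up to $O(1)$. Both are comparable to $|w|$ for long paths. Since $\alpha$ is a leading root, there is $c_0\in(0,1)$ such that
\begin{equation}\label{eq:leading}
\frac{\sv_3}{\sv_1}(\rho_\alpha(g_w))\ll e^{-(1+c_0)A(w)},\qquad\frac{\sv_2}{\sv_1}(\rho_\beta(g_w))\ll e^{-(1+c_0)A(w)}
\end{equation}
for all $\beta\ne\alpha$ with $t_\beta\ne0$. Here $\sv_3=0$ if $\dim V_\alpha=2$.

\subsection{Affine coordinates}\label{ss:coords}
We now work in $V=V_\alpha\cong\R^d$. Hyperconvexity means that $\rho_\alpha|_\Gamma$ is $1$-Anosov and $2$-Anosov (the latter is void if $d=2$), and that for pairwise distinct $z_1,z_2,z_3\in\partial\Gamma$,
\[
\zeta^1(z_1)+\zeta^1(z_2)+\zeta^{d-2}(z_3)=V,\qquad\zeta^{d-1}(z_1)\cap\zeta^{d-1}(z_2)\cap\zeta^2(z_3)=0 .
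\]
For $z\in\partial\Gamma$, choose orthonormal covectors $\phi_z,\phi_z'$ annihilating $\zeta^{d-2}(z)$ with $\ker\phi_z=\zeta^{d-1}(z)$, and an orthonormal basis $e_z,e_z'$ of $\zeta^2(z)$ with $e_z\in\zeta^1(z)$. They are unique up to signs. We abbreviate $\phi_p=\phi_{p_-}$, $e_q=e_{q_+}$, and so on. Define
\[
v_p(e):=\frac{\phi_p'(e)}{\phi_p(e)},\qquad u_q(\phi):=\frac{\phi(e_q')}{\phi(e_q)},
\]
and put $v_p(q):=v_p(e_q)$ and $u_q(p):=u_q(\phi_p)$. These numbers are bounded when $pq$ is a path. By hyperconvexity, $z\mapsto v_p(e_z)$ is injective on $\partial\Gamma-\{p_-\}$, and similarly for $u_q$.

Equivariance of the flags shows that there are real numbers $v_p(w)$ and $u_q(w)$ with
\begin{equation}\label{eq:affine}
\begin{aligned}
v_p(g_we)&=v_p(w)\pm e^{-A_p(w)}v_{pw}(e),\\
u_q(\phi g_w)&=u_q(w)\pm e^{-A^q(w)}u_{wq}(\phi),
\end{aligned}
\end{equation}
where
\begin{align*}
A_p(w)&=2\log\|\phi_pg_w\|-\log\|(\phi_p\wedge\phi_p')g_w\|,\\
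A^q(w)&=2\log\|g_we_q\|-\log\|g_w(e_q\wedge e_q')\|.
\end{align*}
By (D1), both equal $A(w)+O(1)$. Hence $v_p(w)$ and $u_q(w)$ are bounded. Composing the affine maps in \eqref{eq:affine} gives
\[
A_p(ww')=A_p(w)+A_{pw}(w'),\qquad v_p(ww')=v_p(w)\pm e^{-A_p(w)}v_{pw}(w'),
\]
and similarly for $u$. By H\"older continuity, there is $\vartheta\in(0,1)$ such that if $p$ and $p'$ share their last $j$ edges, then for all $w$,
\begin{equation}\label{eq:holder}
A_p(w)=A_{p'}(w)+O(\vartheta^j),\qquad v_p(w)=\pm v_{p'}(w)+O\bigl(\vartheta^j+e^{-A(w)}\bigr),
\end{equation}
with a sign independent of $w$.

\begin{lemma}\label{lem:sep}
An interval of length $O(e^{-n})$ contains $v_p(y)$ for $O(1)$ paths $y$ of level $n$. The same holds for $u_q$. In particular, there are $O(e^n)$ paths of level $n$.
\end{lemma}

\begin{proof}
Extend two such paths $y,y'$ to futures $q,q'$, so that $|v_p(q)-v_p(q')|\ll e^{-n}$. Suppose that $q_+\neq q'_+$, and let $w$ be the prefix of $q$ whose length is the integer part of their Gromov product. The triple $g_w^{-1}(p_-,q_+,q_+')$ lies in a fixed compact set of distinct triples. So injectivity and \eqref{eq:affine} give $|v_p(q)-v_p(q')|\asymp e^{-A(w)}$, whence $|w|\ge|y|-O(1)$.

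Thus, whether or not $q_+=q'_+$, the rays $q$ and $q'$ stay at bounded distance up to time $|y|$. The prefix of $q'$ of length $|y|$ then has level $n$, so it differs from $y'$ by $O(1)$ edges. Therefore $g_y^{-1}g_{y'}$ is bounded, and (C2) applies. The proof for $u_q$ is dual.
\end{proof}

The next lemma explains why the phases below are bilinear. Near real points, $\log|\cdot|$ of a nonvanishing real rational function denotes its holomorphic extension.

\begin{lemma}\label{lem:bilinear}
Let $pzq$ be a path with $|z|$ large. There is $\varkappa\in\R$ with $|\varkappa|\asymp e^{-A(z)}$ such that for every path $p'zq'$ and every complex line $e$ in a fixed small neighborhood of $\zeta^1(q'_+)$,
\[
\log\Bigl|\frac{\phi_{p'}(g_ze)}{\phi_p(g_ze)}\Bigr|=c_{p'}+\varkappa\bigl(u_{zq}(p')-u_{zq}(p)\bigr)v_{pz}(e)+O\bigl(e^{-(1+c_0)A(z)}\bigr),
\]
where $c_{p'}$ is real, bounded, and independent of $e$. In the representation $\rho_\beta$, for $\beta\ne\alpha$ with $t_\beta\ne0$, the same formula holds without the middle term.
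\end{lemma}

\begin{proof}
Write $\phi_{p'}=a\phi_p+a'\phi_p'+\phi''$, where $\phi''$ vanishes on $\zeta^2((zq)_+)$. All three terms are bounded, by transversality. Set $a_0=\phi_{p'}(e_{zq})/\phi_p(e_{zq})$, so that $|a_0|\asymp1$. By (D1), (D2), and \eqref{eq:affine},
\[
\frac{\phi_{p'}(g_ze)}{\phi_p(g_ze)}=a_0\pm a'e^{-A_p(z)}\bigl(v_{pz}(e)-v_{pz}(q)\bigr)+O\Bigl(\frac{\sv_3}{\sv_1}(g_z)\Bigr).
\]
On the other hand,
\[
u_{zq}(p')-u_{zq}(p)=\frac{a'}{a_0}\cdot\frac{(\phi_p\wedge\phi_p')(e_{zq}\wedge e_{zq}')}{\phi_p(e_{zq})^2},
\]
and the last factor is independent of $p'$ and comparable to $1$ in absolute value. Take logarithms and use \eqref{eq:leading}. For $\rho_\beta$, write $\phi_{p'}=a_0\phi_p+\phi''$ with $\phi''$ vanishing on $\zeta^1((zq)_+)$, and use (D2) and \eqref{eq:leading} again.
\end{proof}

\section{Transfer operators and the proofs of Theorems \ref{thm:gap} and \ref{thm:pot}}\label{s:transfer}

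\subsection{A weighted fractal uncertainty principle}
A \emph{weight} is a positive function $W$ on paths with $W(ww')\asymp W(w)W(w')$. Let $p$ be a past and $q$ a future, not necessarily at the same vertex. Let $Y_n(p)$ be the set of paths $y$ following $p$ such that $A(y)\ge n$ and no proper prefix of $y$ satisfies this inequality. Define the set $X_n(q)$ of paths preceding $q$ in the same way, using suffixes. For $\Lambda\in\R$, define the $Y_n(p)\times X_n(q)$ matrix
\[
\K_n(p,q,\Lambda)(y,x):=W(y)W(x)\exp\bigl(i\Lambda u_q(x)v_p(y)\bigr).
\]
We write $\|\cdot\|$ for the $\ell^2$ operator norm.

\begin{theorem}\label{thm:fup}
Let $W$ be a weight and $\varsigma\in\R$. Suppose that
\[
W(y)^2\sum_{x\text{ of level }n}W(x)^2\ll e^{2\varsigma n}
\]
for all $n\in\N$ and all $y$ of level $n$. Then for all $\epsilon>0$, we have
\[
\|\K_n(p,q,\Lambda)\|\ll_\epsilon e^{(\varsigma+\epsilon)n}
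\]
uniformly in $n$, $p$, $q$, and $|\Lambda|\asymp e^n$.
\end{theorem}

We will repeatedly use three operations on matrices:
\begin{enumerate}
\item[(O1)] multiplying the rows and the columns by bounded numbers;
\item[(O2)] deleting rows and columns, or repeating each a bounded number of times;
\item[(O3)] multiplying the entry $(y,x)$ by $\exp\bigl(\sum_jf_j(y)f_j'(x)\bigr)$, where the functions are complex valued and $S=\sum_j\|f_j\|_\infty\|f'_j\|_\infty$ is finite.
\end{enumerate}
The first two increase the operator norm by at most a bounded factor. The third increases it by at most $e^S$, because the exponential series expresses it as a sum of operations (O1).

\begin{lemma}\label{lem:stable}
Let $|\Lambda|\asymp e^n$. Consider a matrix $W(y)W(x)e^{i\Lambda\tilde u(x)\tilde v(y)}$ indexed by paths $y$ following $p$ and $x$ preceding $q$, all of level $n$, where
\[
\tilde v(y)=v_p(y)+O(e^{-n}),\qquad\tilde u(x)=u_q(x)+O(e^{-n}).
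\]
It is obtained from $\K_n(p,q,\Lambda)$ by \textup{(O1)--(O3)} with bounded constants. Its row $y$ comes from a row $y^\flat$ depending only on $y$, and its column $x$ from a column $x^\flat$ depending only on $x$.
\end{lemma}

\begin{proof}
Take $y^\flat\in Y_n(p)$ to be a prefix or an extension of $y$, and similarly for $x^\flat$. These differ from $y$ and $x$ by $O(1)$ edges, so weights change by bounded factors and coordinates by $O(e^{-n})$. The difference of the phases is
\[
\Lambda\bigl(\tilde u(x)-u_q(x^\flat)\bigr)\tilde v(y)+\Lambda u_q(x^\flat)\bigl(\tilde v(y)-v_p(y^\flat)\bigr),
\]
which is of the form required in (O3).
\end{proof}

\subsection{Transfer operators}
We follow Ruelle \cite{Rue76} and Guillop\'e--Lin--Zworski \cite{GLZ04}. For a vertex $\vv$, let
\[
\Xi_\vv\subset\prod_{t_\beta\neq0}\bP(V_\beta\otimes\C)
\]
be the set of points $(\zeta^1_\beta(q_+))_\beta$ for futures $q$ starting at $\vv$. If $w$ goes from $\vv$ to $\vv'$, then $g_w\Xi_{\vv'}\subset\Xi_\vv$. By (D1) and \eqref{eq:leading}, the derivative of $g_w$ near $\Xi_{\vv'}$ is $O(e^{-A(w)})$.

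Choose $\vartheta_1<1$ and $N_0\in\N$ such that this derivative has norm at most $\vartheta_1^{N_0}$ when $|w|=N_0$. For small $r>0$, let $D_\vv(r)$ be the union, over paths $w$ from $\vv$ to any $\vv'$ with $0\le|w|<N_0$, of the images under $g_w$ of the $r\vartheta_1^{-|w|}$-neighborhood of $\Xi_{\vv'}$. This set lies in the $O(r)$-neighborhood of $\Xi_\vv$. For an edge $\ed$ from $\vv$ to $\vv'$, the set $g_\ed D_{\vv'}(r)$ lies in $D_\vv(r)$, at distance $\gg r$ from its complement. Let $D(r)$ be the disjoint union of the sets $D_\vv(r)$, and $D'(r)\subset D(r)$ the union of these images.

Fix a past $p_\vv$ ending at each vertex. For $w$ from $\vv$ to $\vv'$ and $\ee=(e_\beta)\in D_{\vv'}(r)$, set
\[
\mathcal B_w(\ee):=\sum_\beta t_\beta\log\Bigl|\frac{\phi_{\beta,p_\vv}(g_we_\beta)}{\phi_{\beta,p_{\vv'}}(e_\beta)}\Bigr|.
\]
This is a holomorphic cocycle which is real on real points, and $\mathcal B_w=\psi(w)+O(1)$. For a closed path $w$, its value at the attracting fixed point is $\psi(\lambda(g_w))$.

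Let $\varrho$ be the permutation representation of $\Gamma$ on $\ell^2(\Gamma/\Gamma')$. For $s=\sigma+ib$, define the \emph{transfer operator}
\[
\mathcal M_sf(\ee):=\sum_{\ed\text{ ending at }\vv}e^{-s\mathcal B_\ed(\ee)}\varrho(g_\ed)^{-1}f(g_\ed\ee),\qquad\ee\in D_\vv(r),
\]
on square integrable holomorphic functions $f:D(r)\to\ell^2(\Gamma/\Gamma')$. It is of trace class and entire in $s$.

\begin{lemma}\label{lem:det}
We have $R_{\Gamma'}(s)=e^{H(s)}\det(1-\mathcal M_s)$, where $H$ is holomorphic on $\sigma>0$ and bounded on each half-plane $\sigma\geq\epsilon>0$. For $\sigma$ in a compact subset of $(0,\infty)$, large $|b|$, and $\epsilon>0$, we have
\[
\log|R_\Gamma(s)|\le O(|b|^{\delta_\alpha+\epsilon}).
\]
\end{lemma}

\begin{proof}
The holomorphic fixed point formula \cite{Rue76} gives
\[
\tr\mathcal M_s^n=\sum_{w\text{ closed},\,|w|=n}\frac{e^{-s\psi(\lambda(g_w))}\tr\varrho(g_w)^{-1}}{\det(1-dg_w)},
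\]
where $dg_w$ is the derivative at the attracting fixed point. In particular, the determinant does not depend on $r$.

Decomposing $\varrho(\gamma)$ into cycles shows that $R_{\Gamma'}(s)$ is the product over $\mathcal P$ of $\det(1-\varrho(\gamma)^{-1}e^{-s\psi(\lambda(\gamma))})$. By (C3), $\log R_{\Gamma'}$ is therefore given by the same series as $\log\det(1-\mathcal M_s)$ with the denominators omitted, up to finitely many Euler factors. The difference of the two series is dominated by a multiple of $\sum_we^{-\sigma\psi(w)-A(w)}$. This converges for $\sigma>0$ by Lemma~\ref{lem:sep}, which proves the first claim.

For the second, take $r=1/|b|$. The factors $e^{-s\mathcal B_\ed}$ are then bounded on $D(r)$. Each $\Xi_\vv$ is covered by the sets $g_w\Xi_{\vv'}$ with $w$ of level $\log|b|$, which have diameter $O(r)$. Hence $D'(r)$ is covered by $M\ll|b|^{\delta_\alpha+\epsilon}$ balls of radius $\asymp r$ whose doubles lie in $D(r)$ and have bounded overlap. Replace $f$ on each ball by its Taylor polynomial of degree less than $j$. This approximates $\mathcal M_s$ within $O(2^{-j})$ by an operator of rank $O(Mj^{\dim D(r)})$. Weyl's inequality now gives $\log|\det(1-\mathcal M_s)|\le O(M)$.
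\end{proof}

\subsection{Proof of Theorem \ref{thm:gap}}
Take $W(w)=e^{-\sigma_0\psi(w)/2}$. Choose $\mm'\in(0,\mm)$ and $\sigma_1$ with $\delta_{\psi+\mm'\alpha}<\sigma_1<\sigma_0$. Paths of level $n$ satisfy $\psi(y)\ge\mm'n-O(1)$. So by (C2),
\[
W(y)^2\sum_{x\text{ of level }n}W(x)^2\ll\sum_{x\text{ of level }n}e^{-\sigma_0(\psi(x)+\mm'A(x))}\ll e^{-2(\sigma_0-\sigma_1)\mm'n}.
\]
Theorem~\ref{thm:fup} gives $\|\K_n\|\ll e^{-c_1n}$ for some $c_1>0$. We will fix a large $n$ at the end. Implied constants are independent of $n$, $b$, and $\varrho$ unless indicated.

Suppose that $R_{\Gamma'}(s)=0$ with $\sigma_0\le\sigma\le\delta_\psi$ and $|b|$ large. Fix a small $r$, independent of $b$, and write $D=D(r)$ and $D'=D'(r)$. There is a nonzero bounded holomorphic $f$ on $D$ with $\mathcal M_sf=f$. Let $\mathcal X$ be a finite set of paths such that each past ending at $\vv$ has exactly one suffix in $\mathcal X$. Iterating the eigenvalue equation gives
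\begin{equation}\label{eq:eigen}
f=\sum_{x\in\mathcal X}e^{-s\mathcal B_x}\varrho(g_x)^{-1}f\circ g_x\qquad\text{on }D_\vv .
\end{equation}
Put $k=\log|b|$, and let $C_0$ bound the change of $A$ when an edge is added at either end of a path. On the set $\mathcal W=\{w:k\le A(w)\le k+C_0\}$, define
\[
F(w):=W(w)\sup\|f\circ g_w\|.
\]
By \eqref{eq:eigen}, $F$ is not identically zero.

Split each $w\in\mathcal W$ as $zy$, where $y$ is its shortest suffix with $A(y)\ge n$. Fix $z$, which has level $k-n$. Let $\mathcal X_z$ consist of the paths $x$ such that $A(xz)\ge k$ and no proper suffix of $x$ has this property. These paths have level $n$, and $xz\in\mathcal W$. For each $y$ occurring with $z$, choose $\ee_y$ in the image of $g_y$ with $W(zy)\|f(g_z\ee_y)\|\geq F(zy)/2$.

Taylor expansion on a fixed finite cover of $D'$ provides functions $h_j$ on $D'$ with $\sum_j\sup|h_j|\ll1$, and functionals $L_j$ of norm at most $1$ for the supremum norm, such that $\varphi=\sum_jh_jL_j(\varphi)$ on $D'$ for every bounded holomorphic $\varphi$ on $D$. The same holds for Hilbert space valued $\varphi$. Thus \eqref{eq:eigen} gives
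\[
W(zy)f(g_z\ee_y)=\sum_jh_j(\ee_y)\sum_{x\in\mathcal X_z}K(y,x)\,W(xz)L_j\bigl(\varrho(g_x)^{-1}f\circ g_{xz}\bigr),
\]
where
\[
K(y,x)=\frac{W(zy)}{W(xz)}e^{-s\mathcal B_x(g_z\ee_y)}.
\]
Since $\varrho$ is unitary, we obtain
\begin{equation}\label{eq:step}
\sum_yF(zy)^2\ll\|K\|^2\sum_{x\in\mathcal X_z}F(xz)^2 .
\end{equation}

To estimate $K$, let $p$ be the reference past at the initial vertex of $z$, and let $q$ follow $z$. If $x$ starts at $\vv$, then $\phi_{\beta,p_\vv}g_x$ is proportional to $\phi_{\beta,p_\vv x}$. So Lemma~\ref{lem:bilinear} gives
\[
\mathcal B_x(g_z\ee_y)=c_x+t_\alpha\varkappa\bigl(\tilde u(x)-u_{zq}(p)\bigr)\tilde v(y)+O\bigl(e^{-(1+c_0)(k-n)}\bigr).
\]
Here $c_x=\psi(x)+O(1)$ is real, and by \eqref{eq:affine},
\[
\tilde u(x)=u_{zq}(x)+O(e^{-n}),\qquad\tilde v(y)=v_{pz}(y)+O(e^{-n}).
\]
The number $\Lambda=-bt_\alpha\varkappa$ satisfies $|\Lambda|\asymp e^n$. The row factor $\exp(-i\Lambda u_{zq}(p)\tilde v(y))$ is bounded because $\Im\tilde v(y)=O(e^{-n})$. The column factor $e^{-sc_x}$ is $O(W(x)^2)$. Lemma~\ref{lem:stable} therefore yields
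\[
\|K\|\ll\|\K_n(pz,zq,\Lambda)\|+O_n(|b|^{-c_0})\ll e^{-c_1n}+O_n(|b|^{-c_0}).
\]

Each element of $\mathcal W$ has $O(1)$ suffixes of level $k-n$. Summing \eqref{eq:step} over $z$, we get
\[
\|F\|_2\ll\bigl(e^{-c_1n}+O_n(|b|^{-c_0})\bigr)\|F\|_2 .
\]
For a large fixed $n$, this is impossible once $|b|$ exceeds a number $b_0$ independent of $\Gamma'$. There are no zeros with $\sigma>\delta_\psi$, where the Euler product converges absolutely. This proves the theorem for $R_{\Gamma'}$, and hence for $Z_{\Gamma'}$.\qed

\subsection{Proof of Theorem \ref{thm:pot}}
Choose $\sigma_0>\sigma_\psi$ close to $\sigma_\psi$ with no zero on $\Re(s)=\sigma_0$. Apply the Borel--Carath\'eodory inequality to $\log R_\Gamma$ on discs centered on $\Re(s)=\delta_\psi+1$. Theorem~\ref{thm:gap} and Lemma~\ref{lem:det} give
\[
R_\Gamma'(s)/R_\Gamma(s)\ll|b|^{\delta_\alpha+\epsilon}\qquad\text{for $\sigma\ge\sigma_0$ and large $|b|$}.
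\]

Let $\Psi(T)$ be the sum of $\psi(\lambda(\gamma))$ over the pairs $([\gamma],j)\in\mathcal P\times\N$ with $j\psi(\lambda(\gamma))\le T$. Its Laplace--Stieltjes transform is $R'_\Gamma/R_\Gamma$. Let $\varphi$ be a smooth probability density on $[-1,1]$ with Laplace transform $\tilde\varphi$, and let $\Psi_h$ be the convolution of $\Psi$ with $h^{-1}\varphi(\cdot/h)$ for $0<h\le1$. Laplace inversion and a shift of the contour to $\Re(s)=\sigma_0$ give
\[
\Psi_h(T)=\sum_{R_\Gamma(s)=0,\ \Re(s)>\sigma_0}\tilde\varphi(hs)\frac{e^{sT}}{s}+O\bigl(e^{\sigma_0T}h^{-\delta_\alpha-\epsilon}\bigr).
\]
Since $\Psi_h(T-h)\le\Psi(T)\le\Psi_h(T+h)$, removing the smoothing costs $O(he^{\delta_\psi T})$. Taking $h=e^{-(\delta_\psi-\sigma_0)T/(1+\delta_\alpha)}$ and renaming $\epsilon$, we obtain
\[
\Psi(T)=\sum_{j=1}^J\frac{e^{s_jT}}{s_j}+O\bigl(e^{(\tau_\psi+\epsilon)T}\bigr).
\]
Proper powers contribute $O(e^{(\delta_\psi/2+\epsilon)T})$, which is absorbed by \eqref{eq:bounds}. Partial summation completes the proof.\qed

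\section{Non-concentration of the root cocycle}\label{s:thin}

We call a closed set $E\subset\R$ \emph{$(\kappa,m)$-thin} if its open $e^{-2m}$-neighborhood meets every unit interval in a set of measure at most $e^{-\kappa m}$. This section is devoted to the following proposition.

\begin{proposition}\label{prop:thin}
For all $\epsilon>0$, there exists $\eta>0$ with the following property. Let $\kappa\in(0,1)$ and $C_1\in\N$, and let $m_1<m_2<\cdots$ be positive integers. Then there exists $j_0$ such that the following holds for all large $k$.

Let $p$ be a past, and let $E_j(w)$ be $(\kappa,m_j)$-thin sets indexed by $j\le j_0$ and by paths $w$ of length $2C_1m_j$. Then at most $e^{\epsilon k}$ paths $\ed_1\cdots\ed_k$ following $p$ satisfy, for every $j\le j_0$,
\[
A_p(\ed_1\cdots\ed_t)\in E_j(\ed_{t-C_1m_j+1}\cdots\ed_{t+C_1m_j})
\]
for at least $(1-\eta)k$ values of $t$.
\end{proposition}

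\subsection{Reduction to a stationary process}
Let $\Omega$ be the space of triples $\omega=(p,q,E)$, where $pq$ is a path and $E=(E_j(w))_{j\ge1,\,w}$ is a family of $(\kappa,m_j)$-thin sets, possibly empty. We use the Fell topology on closed sets. Thinness is a closed condition by Fatou's lemma, so $\Omega$ is compact and metrizable. Write $q=\ed_1\ed_2\cdots$, and define the homeomorphism
\[
T(p,\ed_1q',E):=(p\ed_1,\,q',\,E-A_p(\ed_1)).
\]
Let $\Omega^j$ be the closed set on which $0\in E_j(w)$, where $w$ consists of the $2C_1m_j$ central edges of $pq$.

Let $\mathcal G$ be the $\sigma$-algebra generated by $(p,E)$. For a $T$-invariant probability measure $\bP$, let $\nu_\omega$ be the conditional law of $q$ given $\mathcal G$, and let $h(\bP)$ be the conditional entropy of $\ed_1$ given $\mathcal G$. The $\sigma$-algebra $T^{-n}\mathcal G$ is generated by $\mathcal G$ and $\ed_1,\dots,\ed_n$. Consequently, $\nu_{T^n\omega}$ is obtained from $\nu_\omega$ by conditioning on $\ed_1\cdots\ed_n$ and shifting. For ergodic $\bP$, the ergodic theorem gives
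\begin{equation}\label{eq:smb}
-\tfrac1n\log\nu_\omega[\ed_1\cdots\ed_n]\to h(\bP)\qquad\text{almost surely}.
\end{equation}

\begin{proposition}\label{prop:erg}
If $\bP$ is ergodic and $h(\bP)>0$, then $\bP(\Omega^j)\to0$ as $j\to\infty$.
\end{proposition}

\begin{proof}[Proof that Proposition \ref{prop:erg} implies Proposition \ref{prop:thin}]
Let $h_0$ be the logarithm of the number of edges, and take $\eta=\epsilon/(2h_0)$. If the conclusion fails, there are counterexamples with $j_0\to\infty$ and $k/m_{j_0}\to\infty$. In each of them, set $E_j(w)=\varnothing$ for $j>j_0$. Choose one of the offending paths uniformly at random, extend it to a future $q$, and choose $0\le t<k$ uniformly. Let $\bP$ be a limit point of the laws of $T^t(p,q,E)$. It is invariant, and $\bP(\Omega^j)\ge1-\eta$ for all $j$.

The pair $(t,\ed_1\cdots\ed_t)$ determines the past and the sets of $T^t(p,q,E)$. By the chain rule, under each of the approximating laws, the entropy of the next edge given any finite $\mathcal G$-measurable partition is at least $\epsilon$. Using a generating sequence of such partitions with $\bP$-null boundaries, we get $h(\bP)\ge\epsilon$.

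The $\sigma$-algebras $T^{-n}\mathcal G$ increase to the Borel $\sigma$-algebra, so invariant sets are $\mathcal G$-measurable up to null sets. Hence $h(\bP)$ is the average of $h$ over the ergodic components, and those with $h>0$ have total mass at least $\epsilon/h_0=2\eta$. Proposition~\ref{prop:erg} gives $\limsup_j\bP(\Omega^j)\le1-2\eta$, a contradiction.
\end{proof}

For the rest of the section, $\bP$ is ergodic and $h:=h(\bP)>0$. The first lemma says that a single small set contains many consecutive blocks, although their conditional laws vary.

\begin{lemma}\label{lem:typical}
Let $\epsilon>0$ and $L\in\N$. For large $n$, there is a set $\mathcal T$ of paths of length $n$, depending measurably on $(p,E)$, such that $\#\mathcal T\le e^{(h+\epsilon)n}$ and the first $L$ blocks of $q$ of length $n$ lie in $\mathcal T$ with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Approximate $\nu_\omega[\ed]$ by a positive probability vector $\varphi(\ed\mid p,E)$, continuous in $(p,E)$, with $\int-\log\varphi(\ed_1\mid p,E)\,d\bP<h+\epsilon/4$. Multiplying along the orbit defines a probability $\varphi(w\mid p,E)$ on paths of length $n$. By the ergodic theorem, with probability $1-o(1)$ each of the $L$ blocks has $\varphi$-probability at least $e^{-(h+\epsilon/2)n}$, computed from the state $(p',E-A')$ at its start. Here $|A'|\ll Ln$.

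Fix a large $l_0$. Replace $p'$ by a fixed past with the same last $l_0$ edges, and $A'$ by the nearest multiple of $1/l_0$. By \eqref{eq:holder} and uniform continuity, each of the $n$ factors changes by a factor of at most $e^{\epsilon/4}$. There are $O_{l_0}(Ln)$ possible rounded states. Let $\mathcal T$ consist of the paths having probability at least $e^{-(h+3\epsilon/4)n}$ from one of them.
\end{proof}

\subsection{Algebraic non-degeneracy}
Let $\mathcal V$ be the space of polynomials of bidegree $(4,2)$ on $V\times\wedge^2V$, with a fixed Euclidean norm. The group $\Gamma$ acts on it by $P\mapsto P\circ g$. We evaluate polynomials at $z\in\partial\Gamma$ using the point $(e_z,e_z\wedge e_z')$, and at a future using its endpoint. Define
\[
I_\omega:=\{P\in\mathcal V:P=0\ \ \nu_\omega\text{-almost everywhere}\},\qquad\|P\|_\omega:=\operatorname{dist}(P,I_\omega).
\]
For $z,z'\in\partial\Gamma$, let $P_{z,z'}:=\phi_z^4\cdot(\phi_{z'}\wedge\phi'_{z'})^2\in\mathcal V$. Let $o(\omega,z)$ be the norm of $P_{p_-,z}\wedge P_{z,p_-}$ in $\wedge^2(\mathcal V/I_\omega)$. It is continuous in $z$.

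\begin{lemma}\label{lem:alg}
For almost every $\omega$, the following hold.
\begin{enumerate}
\item We have $I_\omega\circ g_{\ed_1}=I_{T\omega}$. Hence $o(T\omega,g_{\ed_1}^{-1}z)\asymp o(\omega,z)$ for all $z$.
\item We have $\sup_{\|P\|_\omega=1}\nu_\omega(|P|\le\epsilon)\to0$ as $\epsilon\to0$.
\item We have $o(\omega,z)>0$ for all $z\ne p_-$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Conditioning gives $I_\omega\circ g_{\ed_1}\subset I_{T\omega}$. By invariance of $\bP$, the dimensions are almost surely equal. The second claim follows since $P_{z,z'}\circ g_{\ed_1}$ is $P_{g_{\ed_1}^{-1}z,\,g_{\ed_1}^{-1}z'}$ times a factor $\asymp1$.

(2) Let $\varsigma(\omega)=\sup_{P\notin I_\omega}\nu_\omega(P=0)$. Upper semicontinuity on the unit sphere of $I_\omega^\perp$ shows that $\varsigma(\omega)<1$. Suppose that $\nu_\omega(P=0)>0$ for some $P\notin I_\omega$. By the martingale convergence theorem, for $\nu_\omega$-almost every future in this zero set,
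\[
\nu_{T^n\omega}(P\circ g_{\ed_1\cdots\ed_n}=0)\to1 .
\]
By (1), this implies $\varsigma(T^n\omega)\to1$, which has probability zero by Poincar\'e recurrence. So $\varsigma=0$ almost surely, and (2) follows from compactness of the unit sphere.

(3) By (C1) and (C2), the futures with a given endpoint have $O(1)$ prefixes of each length. So by \eqref{eq:smb}, the law of $q_+$ under $\nu_\omega$ is not a point mass. Write $p=p_nw_n$ with $|w_n|=n$, and let $g_n=g_{w_n}$. By recurrence, for infinitely many $n$ there is $q_n$ in the support of $\nu_{T^{-n}\omega}$ whose endpoint is at distance bounded below from $(w_nq)_+$. Along these $n$, the points $z_n=g_n^{-1}(q_n)_+$ tend to $p_-$ and differ from it. By (1), every element of $I_\omega$ vanishes at every $z_n$.

By (D1),
\[
|\phi_p(e_{z_n})|=\frac{|\phi_{p_n}(e_{q_n})|}{\|\phi_{p_n}g_n\|\,\|g_n^{-1}e_{q_n}\|}\asymp\frac1{\sv_1(g_n)\sv_1(g_n^{-1})},
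\]
and the analogous estimate holds in $\wedge^2V$. For $z\ne p_-$, the factors of $P_{p_-,z}(z_n)$ and $P_{z,p_-}(z_n)$ involving $z$ have nonzero limits. Hence
\[
\frac{P_{p_-,z}(z_n)}{P_{z,p_-}(z_n)}\asymp e^{-2\alpha(\mu(g_n))-2\alpha(\mu(g_n^{-1}))}.
\]
These ratios are nonzero and tend to $0$. So no nontrivial linear combination of the two polynomials lies in $I_\omega$.
\end{proof}

For pasts $p,p'$ ending at the same vertex, define the bounded function on futures
\[
f_{p,p'}:=\tfrac12\log\bigl(P_{p_-,p'_-}/P_{p'_-,p_-}\bigr).
\]
It is H\"older in all its arguments and vanishes for $p=p'$. The definition of $A_p$ gives
\begin{equation}\label{eq:f}
f_{p,p'}(wq)=A_p(w)-A_{p'}(w)+f_{pw,p'w}(q).
\end{equation}
Both polynomials are $\asymp1$ on futures following $p$, so
\[
o(\omega,p'_-)\asymp\min_{c\in\R}\|P_{p_-,p'_-}-cP_{p'_-,p_-}\|_\omega .
\]
Call $\omega$ \emph{$\epsilon_0$-regular} if $\nu_\omega(|P|\le\epsilon_0)\le\frac18$ whenever $\|P\|_\omega=1$. We conclude the following, with an absolute constant $C_2$.
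\begin{enumerate}
\item[(F1)] The oscillation of $f_{p,p'}$ on the support of $\nu_\omega$ is at most $C_2\,o(\omega,p'_-)$.
\item[(F2)] If $\omega$ is $\epsilon_0$-regular and $p'_-\neq p_-$, then every interval of length $\epsilon_0\,o(\omega,p'_-)/C_2$ has mass at most $\frac18$ for $(f_{p,p'})_*\nu_\omega$.
\end{enumerate}

\subsection{Flattening}
We use the following part of Shmerkin's inverse theorem for $L^2$ norms. For a discrete measure, $\|\cdot\|_2$ is the $\ell^2$ norm of its masses.

\begin{theorem}[{\cite[Theorem 2.1]{Shm19}}]\label{thm:inverse}
For all $\varepsilon>0$ and $D_0\in\N$, there exist $D\ge D_0$ and $\varepsilon_1>0$ such that the following holds for all large multiples $M$ of $D$. Let $\pi_1,\pi_2$ be probability measures on $2^{-M}\Z\cap[0,1)$ with
\[
\|\pi_1*\pi_2\|_2\ge2^{-\varepsilon_1M}\|\pi_1\|_2 .
\]
Then there are a set $B$ with $\pi_2(B)\ge2^{-\varepsilon M}$ and a set $S\subset\{0,\dots,M/D-1\}$ with
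\[
\|\pi_1\|_2^2\le2^{\varepsilon M-D\#S},
\]
such that for every other index $s$, the intersection of $B$ with any interval of length $2^{-sD}$ is covered by four intervals of length $2^{-(s+1)D}$.
\end{theorem}

\begin{lemma}\label{lem:flat}
For all $\gamma\in(0,1)$, there exist $l\in\N$ and events $\Omega_M$ with $\bP(\Omega_M)\to1$ such that the following holds for large $M$ and almost every $\omega$. Let $p'$ end at the same vertex as $p$, with $o(\omega,p'_-)\ge2^{-\gamma M/10}$. Let $F$ differ from $f_{p,p'}$ by a constant plus $O(2^{-M})$. Then every measure $0\le\pi\le F_*(\nu_\omega|_{\Omega_M})$ satisfies
\[
\int_{|\xi|\le2^M}|\hat\pi(\xi)|^{2l}\,d\xi\ll2^{2\gamma M}.
\]
Here $\nu_\omega|_{\Omega_M}$ is the restriction to the futures $q'$ with $(p,q',E)\in\Omega_M$. The implied constant may depend on $\gamma$ and $\bP$.
\end{lemma}

\begin{proof}
\textit{Step 1: Scales.}
Put $f=f_{p,p'}$ and $o_j=o(T^j\omega,(p'\ed_1\cdots\ed_j)_-)$. We have $o_{j+1}\asymp o_j$ by Lemma~\ref{lem:alg}, and $o_j\ll\vartheta^j$ by H\"older continuity. For integers $\gamma M/10<t\le M$, let $j(t)$ be the first $j$ with $o_j\le2^{-t}$. This is a stopping time with $o_{j(t)}\asymp2^{-t}$. Moreover, $j(t)\le C_3M$ for an absolute constant $C_3$, and each $j$ equals $j(t)$ for at most $C_3$ values of $t$.

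Let $\Omega_M$ be the event that $T^j\omega$ is $\epsilon_0$-regular for all but $\gamma M/(6C_3)$ indices $j\le C_3M$. By Lemma~\ref{lem:alg}(2) and the ergodic theorem, we can fix $\epsilon_0$ so that $\bP(\Omega_M)\to1$. Then fix an integer $D_1$ with $2^{D_1}$ sufficiently large compared to $1/\epsilon_0$ and the absolute constants above.

\smallskip
\textit{Step 2: Sets with little branching have small mass.}
Let $D\geq10D_1$. Let $B$ be a set with the covering property of Theorem~\ref{thm:inverse} for a proportion at least $\gamma$ of the indices $s$ with $(s+1)D\le M$. We claim that for large $M$,
\begin{equation}\label{eq:sparse}
\nu_\omega\bigl(\Omega_M\cap\{\operatorname{dist}(f,B)\le2^{-M}\}\bigr)\le D_12^{-\gamma M/(6D_1)}.
\end{equation}

Call $t$ \emph{sparse} if $t>\gamma M/10$ and $sD+D_1\le t\le(s+1)D-D_1$ for one of these indices $s$. At least $\gamma M/3$ integers are sparse. Call a sparse $t$ \emph{useful} if $T^{j(t)}\omega$ is $\epsilon_0$-regular. On $\Omega_M$, at least $\gamma M/6$ integers are useful, so some residue class modulo $D_1$ contains at least $\gamma M/(6D_1)$ of them.

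Let $\mathcal S_t$ be the event that $f$ comes within $2^{-M}$ of $B$ on the support of $\nu_\omega$ conditioned on $\ed_1\cdots\ed_{j(t)}$. These events decrease in $t$, and they all hold when $\operatorname{dist}(f,B)\le2^{-M}$. By \eqref{eq:f} and (F1), the oscillation of $f$ on this support is $O(2^{-t})$. Suppose that $t$ is useful. Then $\mathcal S_{t+D_1}$ forces $f$ into four intervals of length $O(2^{-t-D_1})$ which are determined at time $j(t)$. By (F2), this has conditional probability at most $\frac12$. Therefore, along each residue class,
\[
\mathbf 1_{\mathcal S_t}\,2^{\#\{\text{useful $t'<t$ in the class}\}}
\]
is a supermartingale. Markov's inequality and a union bound give \eqref{eq:sparse}.

\smallskip
\textit{Step 3: Iteration.}
Apply Theorem~\ref{thm:inverse} with $D_0=10D_1$ and $\varepsilon=\gamma/(20D_1)$. Rounding $M$ down to a multiple of $D$ only affects constants. Let $\pi_0$ be the discretization of $f_*(\nu_\omega|_{\Omega_M})$ at scale $2^{-M}$. Let $\pi_1$ be any discrete measure at this scale with mass at most $1$ and bounded support. Split both measures into pieces supported in intervals of length $\frac12$.

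Pieces of $\pi_0$ of mass less than $2^{-\varepsilon M}$ are handled by Young's inequality. For the other pieces, after normalization, a set $B$ as in Theorem~\ref{thm:inverse} has $\pi_0(B)\ge2^{-2\varepsilon M}$. So \eqref{eq:sparse} forces $D\#S\ge(1-\gamma)M$. With $\varepsilon_2=\min(\varepsilon,\varepsilon_1)$, it follows that
\[
\|\pi_1*\pi_0\|_2\ll\max\bigl(2^{-\varepsilon_2M}\|\pi_1\|_2,\ 2^{-(1-2\gamma)M/2}\bigr),
\]
where the constant depends on the length of the support. For $l=\lceil1/\varepsilon_2\rceil+1$, iteration gives $\|\pi_0^{*l}\|_2^2\ll2^{-(1-2\gamma)M}$.

Up to a constant, this bound is preserved by translation, by moving mass through distances $O(2^{-M})$, and by decreasing the measure. Plancherel's theorem completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:erg}}
Write $m=m_j\to\infty$ and $M=\lceil3m/\log2\rceil$. Apply Lemma~\ref{lem:flat} with $\gamma=\kappa/12$.

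\smallskip
\textit{Step 1: Parameters.}
Let $n=\lfloor\gamma_1M\rfloor$, where $\gamma_1>0$ is chosen below. Call two paths of length at least $n$ \emph{close} if their suffixes $w,w'$ of length $n$ satisfy $|g_wg_{w'}^{-1}|\le C_4$, where $C_4$ is a large absolute constant. For a given $w$ there are $O(1)$ such $w'$.

If pasts $p$ and $p'$ are not close, then their rays have diverged by time $n$. So $g_wp_-$ and $g_wp'_-$ are at distance at least an absolute constant $r_1>0$. Let $o_*(\omega)>0$ be the minimum of $o(\omega,z)$ over the points $z$ at distance at least $r_1$ from $p_-$. By Lemma~\ref{lem:alg}(1), we can fix $\gamma_1$ so small that
\begin{equation}\label{eq:ostar}
o(\omega,p'_-)\ge2^{-\gamma M/10}\quad\text{if $p'$ is not close to $p$ and $o_*(T^{-n}\omega)\ge2^{-n}$}.
\end{equation}

Fix an integer $l'\geq l$ with $2^Me^{-2l'hn}\le1$ for large $m$, and put $L=2l'$. Let $M_0$ be a fixed even multiple of $n$ with $\vartheta^{M_0}\le2^{-M}$ and $M_0\ge2C_1m$, and put $U=e^{hM_0}$. Finally, let $\epsilon>0$ be small. We write $\lesssim$ for inequalities up to a factor $e^{O(\epsilon m)}$ for large $m$. The implied constant may depend on the preceding choices, but not on $\epsilon$.

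\smallskip
\textit{Step 2: Typical words.}
Split the beginning of $q$ into blocks of length $M_0$,
\[
z_0\,x_1y_1z_1\,x_2y_2z_2\cdots x_Ly_Lz_L ,
\]
and let $t$ be the midpoint of $z_L$. By stationarity, $\bP(\Omega^j)$ is the probability that $A_p(\ed_1\cdots\ed_t)$ lies in a thin set determined by $E$ and $z_L$. We condition on $(p,E)$ from now on.

Take $\mathcal T$ from Lemma~\ref{lem:typical}, and let $\mathcal T'$ be the set of paths of length $M_0$ which are concatenations of elements of $\mathcal T$. Then $\#\mathcal T'\lesssim U$, and each path is close to $\lesssim Ue^{-hn}$ elements of $\mathcal T'$.

Let $t_i$ be the time at which $y_i$ starts, and let $\Omega'_i$ be the event that $T^{t_i}\omega\in\Omega_M$ and $o_*(T^{t_i-n}\omega)\ge2^{-n}$. Define
\begin{align*}
\bar\nu_{i,x}(y)&:=\bP(\{y_i=y\}\cap\Omega_i'\mid\mathcal G,\ x_i=x),\\
G_i&:=\{(x,y)\in\mathcal T'\times\mathcal T':\bar\nu_{i,x}(y)\ge e^{-\epsilon m}/\#\mathcal T'\}.
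\end{align*}
The probability that $\Omega_i'$ holds, $x_i,y_i\in\mathcal T'$, and $(x_i,y_i)\notin G_i$ is at most $e^{-\epsilon m}$. Together with \eqref{eq:smb}, this shows that outside an event of probability $o(1)$:
\begin{itemize}
\item all the blocks lie in $\mathcal T'$, and $(x_i,y_i)\in G_i$ for all $i$;
\item the whole word has $\nu_\omega$-measure $\lesssim U^{-(3L+1)}$.
\end{itemize}

Fix the separators $z_0,\dots,z_L\in\mathcal T'$, for which there are $\lesssim U^{L+1}$ choices. By \eqref{eq:holder},
\[
A_p(\ed_1\cdots\ed_t)=A_p(z_0)+\sum_{i=1}^LX_i(x_i,y_i)+O(L2^{-M}).
\]
Here $X_i(x,y)=A_{\bar z}(xyz_i)$ for a fixed past $\bar z$ ending in $z_{i-1}$, and only the first half of $z_L$ is used when $i=L$. Let $\pi_i$ be $U^{-2}$ times the sum of the point masses at $X_i(x,y)$, over the pairs in $G_i$ that fit between the separators. It suffices to prove that $\pi=\pi_1*\dots*\pi_L$ gives mass $\lesssim e^{-\kappa m/4}$ to the $O(L2^{-M})$-neighborhood of any thin set, and then to take $\epsilon$ small.

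\smallskip
\textit{Step 3: The Fourier transform.}
By the Cauchy--Schwarz inequality,
\[
|\hat\pi_i(\xi)|^2\lesssim U^{-3}\sum_{x,x'\in\mathcal T'}\Bigl|\sum_{y}e^{i\xi(X_i(x,y)-X_i(x',y))}\Bigr|,
\]
where $y$ ranges over the paths for which both $(x,y)$ and $(x',y)$ occur in $\pi_i$. Close pairs contribute $\lesssim e^{-hn}$.

Consider a pair which is not close. The counting measure on these $y$ is $\lesssim U\bar\nu_{i,x}$. In turn, $\bar\nu_{i,x}$ is an average, of total mass at most $1$, of the laws of the first $M_0$ edges under measures $\nu_{\omega'}|_{\Omega_M}$. Each such $\omega'$ has a past $\tilde p$ ending in $x$ and satisfies $o_*(T^{-n}\omega')\ge2^{-n}$. By \eqref{eq:holder} and \eqref{eq:f}, the function $X_i(x,\cdot)-X_i(x',\cdot)$ differs from $f_{\tilde p,\bar zx'}$ by a constant plus $O(2^{-M})$. Thus \eqref{eq:ostar}, Lemma~\ref{lem:flat}, and Minkowski's inequality show that the inner sum has norm $\lesssim U2^{\gamma M/l'}$ in $L^{2l'}([-2^M,2^M])$.

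By the choice of $l'$, the close pairs contribute $\lesssim1$ to the $L^{2l'}$ norm of $|\hat\pi_i|^2$. So $\int_{|\xi|\le2^M}|\hat\pi_i|^{2L}\lesssim2^{2\gamma M}$, and H\"older's inequality gives
\[
\int_{|\xi|\le2^M}|\hat\pi(\xi)|^2\,d\xi\lesssim2^{2\gamma M}.
\]
Now smooth $\pi$ at scale $2^{-M}$ by a nonnegative kernel with Fourier support in $[-2^M,2^M]$. The support of $\pi$ has diameter $O(m)$. By Cauchy--Schwarz and Plancherel, the mass in question is
\[
\lesssim(me^{-\kappa m})^{1/2}2^{\gamma M}\lesssim e^{-\kappa m/4}.
\]
This completes the proof.\qed

\section{An interpolation norm and the proof of Theorem \ref{thm:fup}}\label{s:fup}

Replacing $W$ by $We^{-\varsigma A/2}$, we may assume that $\varsigma=0$.

\subsection{Preliminary lemmas and constants}
For a matrix $K$, let $|K|$ be the largest Euclidean norm of a row or a column. If $K$ has at most $Q$ rows and at most $Q$ columns, then $|K|\le\|K\|\le\sqrt Q\,|K|$. Fix $\theta\in(0,\frac12]$, and define the Lions--Peetre type norm
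\[
N(K):=\inf\Bigl\{\sum_j\|K_j\|^{1-\theta}|K_j|^\theta:K=\sum_jK_j\Bigr\}.
\]
Then $N(K)\le\|K\|\le Q^{\theta/2}N(K)$. The operations (O1)--(O3) affect $N$ just as they affect the operator norm. Define
\[
c:=\limsup_{n\to\infty}\frac1n\log\sup\bigl\{N(\K_n(p,q,\Lambda)):p,\ q,\ e^n\le|\Lambda|\le e^{n+1}\bigr\}.
\]
By hypothesis $|\K_n|\ll1$, and by Lemma~\ref{lem:sep} we may take $Q\ll e^n$. So $c\le\frac12$. By Lemma~\ref{lem:stable}, for all $\epsilon>0$ we have $N(\K_n)\ll_\epsilon e^{(c+\epsilon)n}$ whenever $|\Lambda|\asymp e^n$.

If $c\le0$ for every $\theta$, then Theorem~\ref{thm:fup} follows by letting $\theta\to0$. We therefore assume that $c>0$ and derive a contradiction.

Suppose that the columns of a matrix are indexed by sequences $(x_1,\dots,x_l)$ and its rows by sequences $(y_1,\dots,y_l)$. Suppose also that the possible values of $x_a$ depend only on $x_{>a}$, and those of $y_a$ only on $y_{<a}$. We call the matrix a \emph{circuit} if it has the form
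\[
M(y,x)=\prod_{a=1}^lG_a(y_a,x_a),
\]
where each \emph{gate} $G_a$ is a matrix which may depend on $(x_{>a},y_{<a})$. Suprema below are taken over this dependence.

\begin{lemma}\label{lem:circuit}
Let $M$ be a circuit and $K$ a matrix. Suppose that $K$ and all the gates have at most $Q$ rows and at most $Q$ columns.
\begin{enumerate}
\item We have $\|M\|\le\prod_a\sup\|G_a\|$ and $|M|\le\prod_a\sup|G_a|$.
\item If $N(K)\le B$, then $K=\sum_rK^r$, where $r$ runs over the powers of two in $[1,\sqrt Q]$, with $\|K^r\|\le4Br^\theta$ and $|K^r|\le2Br^{\theta-1}$.
\item If moreover $|K|\ll1$ and $B\ge1$, there is such a decomposition with constants depending on $\theta$, at most $1+\log_2Q$ terms, and $r\ge B/2$ in every term. The set of values of $r$ depends only on $B$ and $Q$.
\item We have $N(M)\le\prod_a4(1+\log_2Q)\sup N(G_a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The circuit is the composition of $l$ block diagonal operators, the $a$-th of which maps functions of $(x_{\ge a},y_{<a})$ to functions of $(x_{>a},y_{\le a})$. This gives the first bound. For the norm of a row, sum successively over $x_1,\dots,x_l$. For the norm of a column, sum over $y_l,\dots,y_1$.

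(2) Take a decomposition of cost at most $2B$, and collect the terms for which $r\le\|K_j\|/|K_j|<2r$.

(3) Let $r_0$ be the largest power of two not exceeding $B$, and merge the terms with $r\le r_0$. Their sum has operator norm $\ll Br_0^\theta$. It also equals $K-\sum_{r>r_0}K^r$, so its row and column norms are $\ll1+Br_0^{\theta-1}\ll Br_0^{\theta-1}$.

(4) Decompose every gate by (2), expand the product, and apply (1) to each term. The powers of $r$ cancel in $\|\cdot\|^{1-\theta}|\cdot|^\theta$.
\end{proof}

\subsection{Factorization into windows}\label{ss:windows}
Let $k\ge m$, $l=\lceil k/m\rceil$, and $|\Lambda|\asymp e^k$. Split $y\in Y_k(p)$ into \emph{windows} $y_1\cdots y_l$, where for $a<l$ the path $y_{\le a}$ is the shortest prefix with $A\ge am$. Split $x\in X_k(q)$ as $x_1\cdots x_l$, where for $a<l$ the path $x_{>a}$ is the shortest suffix with $A\ge k-am$. The windows with $a<l$ have level $m$, and the last ones have level $k-(l-1)m$.

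By \eqref{eq:affine}, we have $v_p(y)=\sum_av_a$ and $u_q(x)=\sum_au_a$, where
\[
v_a=\pm e^{-A_p(y_{<a})}v_{py_{<a}}(y_a),\qquad u_a=\pm e^{-A^q(x_{>a})}u_{x_{>a}q}(x_a).
\]
We write $v_{>a}$, $u_{\le a}$, and so on for partial sums. For $a<l$, we have $|v_{>a}|\ll e^{-am}$ and $|u_{\le a}|\ll e^{am-k}$. In the identity
\[
\Lambda u_q(x)v_p(y)=\sum_a\Lambda(u_av_a+u_{>a}v_a)+\sum_a\Lambda u_av_{>a},
\]
each term of the last sum is therefore a bounded product of a function of $x$ and a function of $y$. Hence $\K_k(p,q,\Lambda)$ is obtained by (O1) and (O3), at a total cost $e^{O(l)}$, from the circuit with gates
\begin{equation}\label{eq:gate}
G_a(y_a,x_a)=W(y_a)W(x_a)\,e^{i\Lambda u_av_a}\,e^{i\Lambda u_{>a}v_a}.
\end{equation}
These two operations commute with setting entries equal to zero.

For a given $(x_{>a},y_{<a})$, the last factor in \eqref{eq:gate} is a unimodular row factor. So Lemma~\ref{lem:stable} compares each gate whose windows have level $m$ with $\K_m(py_{<a},x_{>a}q,\Lambda_a)$, where
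\begin{equation}\label{eq:freq}
\log|\Lambda_a|=\log|\Lambda|-A_p(y_{<a})-A^q(x_{>a})=m+O(1).
\end{equation}

\subsection{A gain for most frequencies}

\begin{proposition}\label{prop:gain}
Let $\epsilon,C>0$, let $n$ be large, and put $m=4n$. For all $p$ and $q$, there exist closed sets $E(y)$ and $E(x)$ contained in $[m-C,m+C]$, indexed by the rows and the columns of $\K_m(p,q,\cdot)$, with the following properties.
\begin{enumerate}
\item The $e^{-5n}$-neighborhood of each of them has measure at most $e^{-cn/2}$.
\item If $|\log|\Lambda|-m|\le C$, then the submatrix of $\K_m(p,q,\Lambda)$ formed by the rows and columns whose sets do not contain $\log|\Lambda|$ satisfies
\[
N\le e^{(c+\epsilon-\theta c/16)m}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By complex conjugation, we may assume that $\Lambda>0$. Write $\Lambda=\Lambda_0+te^{2n}$ with $\Lambda_0\in e^{2n}\Z$ and $t\in[0,1]$. Split the paths into four windows of level $n$. We use the subscript $\I$ for windows $1,2$ together and $\II$ for windows $3,4$ together.

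\smallskip
\textit{Step 1: Decomposition.}
Since $|u_\I|,|v_\II|\ll e^{-2n}$, the phase $te^{2n}u_q(x)v_p(y)$ equals $te^{2n}u_\II v_\I$ up to terms allowed in (O3). So, at a bounded cost, we may replace $\K_m(p,q,\Lambda)$ by the circuit \eqref{eq:gate} for $\Lambda_0$, multiplied entrywise by $\exp(ite^{2n}u_\II v_\I)$.

Decompose its gates by Lemma~\ref{lem:circuit}(3) with $B=e^{(c+\epsilon/2)n}$. We get a sum of $O(n^4)$ matrices of the form
\[
M_t=M_\II D_tM_\I .
\]
Here $M_\I$ is the composition of the first two gates and is block diagonal in $x_\II$. The operator $M_\II$ is the composition of the last two gates and is block diagonal in $y_\I$. Neither depends on $t$. The operator $D_t$ multiplies functions of $(y_\I,x_\II)$ by $\exp(ite^{2n}u_\II v_\I)$. The gates of $M_t$ satisfy
\[
\|G_a\|\le P_a,\qquad|G_a|\le P_a/r_a,\qquad P_a\asymp Br_a^\theta,\qquad r_a\ge e^{cn}/2 .
\]
Put $P=\prod_aP_a$ and $P'=\prod_aP_a/r_a$. Then $\|M_t\|\le P$, $|M_t|\le P'$, and $P^{1-\theta}P'^{\theta}\ll B^4$.

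\smallskip
\textit{Step 2: Averaging over $t$.}
Fix an integrable function $\varphi\ge0$ with $\varphi\ge1$ on $[-1,2]$ and with $\hat\varphi$ supported in $[-1,1]$. Let $\mathbf 1_y$ be the basis vector of a row $y$. We claim that
\begin{equation}\label{eq:avg}
\int\varphi(t)\|M_tM_t^*\mathbf 1_y\|^2\,dt\ll e^{-2cn}(PP')^2 .
\end{equation}
The vector $F=M_\I M_\I^*M_\II^*\mathbf 1_y$ is a function of $(y_\I',x_\II)$ with $\|F\|\le P_1P_2P'$. Since $M_\II^*\mathbf 1_y$ is supported on $y'_\I=y_\I$ and $M_\I$ is block diagonal in $x_\II$,
\begin{equation}\label{eq:MM}
M_tM_t^*\mathbf 1_y=M_\II\bigl(e^{it\xi(y'_\I)u_\II}F\bigr),\qquad\xi(y'_\I):=e^{2n}\bigl(v_\I(y'_\I)-v_\I(y_\I)\bigr).
\end{equation}
We split $F$ according to the size of $\xi$.

First consider the part where $|\xi|\le e^n$. By Lemma~\ref{lem:sep}, it involves $O(1)$ values of $y_1'$. When $y_1'$ is fixed, the first gate is reduced to a single row, so the corresponding part of $M_\I$ has norm at most $P_1P_2/r_1$. This part of $F$ thus has norm $\ll P_1P_2P'/r_1$, and it contributes $\ll(PP'/r_1)^2$ to \eqref{eq:avg}.

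Next fix $y'_\I$ with $|\xi(y'_\I)|>e^n$. Distinct values of $y_\I'$ contribute orthogonally to \eqref{eq:MM}. Split $F(y_\I',\cdot)$ further according to the value of $x_4$. Two of the resulting terms in \eqref{eq:MM} are orthogonal with respect to $\varphi(t)\,dt$ unless they contain values of $u_\II$ within $e^{-n}$ of each other. By Lemma~\ref{lem:sep}, each term is therefore orthogonal to all but $O(1)$ others. When $x_4$ is fixed, the last gate is reduced to a single column, so the corresponding part of $M_\II$ has norm at most $P_3P_4/r_4$. The total contribution is
\[
\ll(P_3P_4/r_4)^2\|F\|^2\le(PP'/r_4)^2 .
\]
This proves \eqref{eq:avg}. Transposing the circuit reverses the order of the windows and gives the same estimate for $M_t^*M_t\mathbf 1_x$.

\smallskip
\textit{Step 3: The exceptional sets.}
Let $E(y)$ be the set of values $\log\Lambda\in[m-C,m+C]$ for which
\[
\|M_tM_t^*\mathbf 1_y\|\ge e^{-cn/2}PP'
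\]
for at least one of the $O(n^4)$ matrices. Define $E(x)$ similarly. By \eqref{eq:MM}, the $t$-derivative of the vector on the left has norm $\ll e^{2n}PP'$. A change of $e^{-5n}$ in $\log\Lambda$ is a change of $O(e^{-3n})$ in $t$. Since $c\le\frac12$, the inequality persists under such a change with an extra factor $\frac12$. By \eqref{eq:avg} and Markov's inequality, the neighborhood in (1) has measure $\ll n^4e^{-cn}$. This proves (1).

\smallskip
\textit{Step 4: The gain.}
Write $M_t=M'+M''$, where $M''$ is the part of the singular value decomposition with singular values greater than $e^{-cn/4}P$. Then $\|M'\|\le e^{-cn/4}P$ and $|M'|\le P'$. Also $\|M''\|\le P$, and if $\log\Lambda\notin E(y)$, the spectral theorem gives
\[
\|M''^*\mathbf 1_y\|\le\frac{\|M_tM_t^*\mathbf 1_y\|}{e^{-cn/4}P}\le e^{-cn/4}P' .
\]
The same holds for columns. On the submatrix in (2), we therefore have
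\[
N(M_t)\le2e^{-\theta cn/4}P^{1-\theta}P'^\theta\ll e^{-\theta cn/4}B^4 .
\]
Summing over the $O(n^4)$ matrices proves (2) for large $n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fup}}
We choose constants in the following order. Every $y\in Y_k(p)$ has length between $k/C_5$ and $C_5k$, for an absolute constant $C_5$ and large $k$. Let $\eta$ be given by Proposition~\ref{prop:thin} with $c/(2C_5)$ in place of its $\epsilon$. Let $\eta_1$ be a sufficiently small absolute multiple of $\eta$, and set $\epsilon=\eta_1\theta c/64$. Let $m_j=2^{j+1}n_0$, where $n_0$ is large. Let $j_0$ be given by Proposition~\ref{prop:thin} for this sequence, for $\kappa=c/10$, and for a large absolute constant $C_1$. Finally, let $k\to\infty$, and consider $\K=\K_k(p,q,\Lambda)$ with $e^k\le|\Lambda|\le e^{k+1}$.

\smallskip
\textit{Step 1: Labels.}
For each $j\le j_0$, split the paths into windows at the scale $m=m_j$ as in Subsection~\ref{ss:windows}. These splittings are nested. Consider a window $a$ other than the last one. Let $\bar p$ be a past chosen as a function of the last $O(m)$ edges of $py_{<a}$ and ending with them, where we use enough edges that the error in \eqref{eq:holder} is $O(e^{-m})$. Lemma~\ref{lem:stable} then compares the gate $G_a$ with $\K_m(\bar p,x_{>a}q,\pm\Lambda_a)$.

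Take the sets given by Proposition~\ref{prop:gain} for $(\bar p,x_{>a}q)$. The \emph{label} of the window records whether $\log|\Lambda_a|\in E(y_a^\flat)$ and whether $\log|\Lambda_a|\in E(x_a^\flat)$. The window is \emph{good} if neither holds. The first condition depends only on $(x_{>a},y_{\le a})$, and the second only on $(x_{\ge a},y_{<a})$.

The \emph{type} of an entry $(y,x)$ is the largest $j\le j_0$ for which at least $\eta_1k/m_j$ windows at the scale $m_j$ are good. It is $0$ if there is no such $j$. Write $\K=\sum_{j=0}^{j_0}\K^{(j)}$ by separating the entries according to type.

\smallskip
\textit{Step 2: Entries of positive type.}
Let $j\ge1$ and $m=m_j$. Whether an entry has type $j$ is determined by its labels at the scales $m_j,\dots,m_{j_0}$, for which there are at most $16^{k/m}$ possibilities. Fix one of them which gives type $j$.

The ends of the windows at larger scales are ends of windows at the scale $m$. So prescribing all these labels amounts to setting some rows and columns of each gate $G_a$ at the scale $m$ equal to zero, in a way depending only on $(x_{>a},y_{<a})$. The result is again a circuit. Its last gate has $N=O_{j_0,n_0}(1)$, and all its other gates have $N\ll e^{(c+\epsilon)m}$. By Proposition~\ref{prop:gain}, at least $\eta_1k/m$ of them have $N\ll e^{(c+\epsilon-\theta c/16)m}$. Lemma~\ref{lem:circuit}(4) gives
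\[
N(\K^{(j)})\ll_{j_0,n_0}O(m)^{k/m}\,e^{(c+\epsilon-\eta_1\theta c/16)k}\le e^{(c-2\epsilon)k},
\]
provided that $n_0$ was chosen so large that the factor $O(m)^{1/m}$ is at most $e^\epsilon$.

\smallskip
\textit{Step 3: Entries of type $0$.}
Fix a column $x$ and a scale $m=m_j$. If the window $a$ is not good, then \eqref{eq:freq} gives
\[
A_p(y_{<a})\in\log|\Lambda|-A^q(x_{>a})-\bigl(E(y_a^\flat)\cup E(x_a^\flat)\bigr).
\]
The set on the right lies within $O(1)$ of $(a-1)m$. It is determined by $a$, $\bar p$, and $y_a$.

Write $y=\ed_1\ed_2\cdots$, and let $t$ be a position in $y_a$ at distance at least $C_1m$ from the ends of $y$. Let $w$ consist of the $2C_1m$ edges around $t$. The path $w$ and the positions of the two ends of $y_a$ within it determine $\bar p$ and $y_a$. By \eqref{eq:holder}, they also determine $A_p(\ed_1\cdots\ed_t)-A_p(y_{<a})$ up to an error $e^{-2m}$.

Translate the displayed set by this quantity, take its closed $e^{-2m}$-neighborhood, and take the union over the $O(m^2)$ possible positions and over all $a$. We obtain a set $E_j(w)$, independent of $y$, with $A_p(\ed_1\cdots\ed_t)\in E_j(w)$. Only $O(1)$ values of $a$ contribute to any unit interval, and $O(m^2)e^{-cm/8}\le e^{-cm/10}$ for large $n_0$. So Proposition~\ref{prop:gain}(1) shows that $E_j(w)$ is $(c/10,m_j)$-thin.

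Now suppose that $(y,x)$ has type $0$. Windows have length $O(m_j)$. So for every $j\le j_0$, the preceding inclusion holds at all but $O(\eta_1k+m_{j_0})\le\eta|y|$ positions $t$. Apply Proposition~\ref{prop:thin} to each possible length of $y$. It shows that each column of $\K^{(0)}$ has at most $C_5ke^{ck/2}\le e^{ck}$ nonzero entries. The rows have bounded norm, so the Cauchy--Schwarz inequality gives
\[
N(\K^{(0)})\le\|\K^{(0)}\|\ll e^{ck/2}.
\]

Combining Steps 2 and 3, we obtain
\[
N(\K)\ll_{j_0,n_0}e^{(c-2\epsilon)k}+e^{ck/2}
\]
for all large $k$, uniformly in $p$, $q$, and $\Lambda$. This contradicts the definition of $c$. Hence $c\le0$ for every $\theta$, and Theorem~\ref{thm:fup} follows.\qed

\begin{thebibliography}{PSW23}

\bibitem[Aus22]{Aus22} T.~Austin, \emph{A new dynamical proof of the Shmerkin--Wu theorem}, J. Mod. Dyn. \textbf{18} (2022).

\bibitem[BKS24]{BKS24} S.~Baker, O.~Khalil, and T.~Sahlsten, \emph{Fourier decay from $L^2$-flattening}, preprint, 2024.

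\bibitem[BPS19]{BPS19} J.~Bochi, R.~Potrie, and A.~Sambarino, \emph{Anosov representations and dominated splittings}, J. Eur. Math. Soc. \textbf{21} (2019).

\bibitem[BD17]{BD17} J.~Bourgain and S.~Dyatlov, \emph{Fourier dimension and spectral gaps for hyperbolic surfaces}, Geom. Funct. Anal. \textbf{27} (2017).

\bibitem[BD18]{BD18} J.~Bourgain and S.~Dyatlov, \emph{Spectral gaps without the pressure condition}, Ann. of Math. (2) \textbf{187} (2018).

\bibitem[BS79]{BS79} R.~Bowen and C.~Series, \emph{Markov maps associated with Fuchsian groups}, Publ. Math. IH\'ES \textbf{50} (1979).

\bibitem[BuS10]{BuS10} A.~Bufetov and C.~Series, \emph{A pointwise ergodic theorem for Fuchsian groups}, arXiv:1010.3362.

\bibitem[CS24]{CS24} M.~Chow and P.~Sarkar, \emph{Exponential prime orbit theorems for Anosov subgroups}, arXiv preprint, 2024.

\bibitem[CD26]{CD26} A.~Cohen and S.~Dyatlov, \emph{A $1/40$ spectral gap for surfaces with $\delta=1/2$}, arXiv:2609.30261.

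\bibitem[DMS24]{DMS24} B.~Delarue, D.~Monclair, and A.~Sanders, \emph{Locally homogeneous Axiom A flows I: projective Anosov subgroups and exponential mixing}, arXiv preprint, 2024.

\bibitem[Dol98]{Dol98} D.~Dolgopyat, \emph{On decay of correlations in Anosov flows}, Ann. of Math. (2) \textbf{147} (1998).

\bibitem[DJ17]{DJ17} S.~Dyatlov and L.~Jin, \emph{Resonances for open quantum maps and a fractal uncertainty principle}, Comm. Math. Phys. \textbf{354} (2017).

\bibitem[DZa16]{DZa16} S.~Dyatlov and J.~Zahl, \emph{Spectral gaps, additive energy, and a fractal uncertainty principle}, Geom. Funct. Anal. \textbf{26} (2016).

\bibitem[DZw20]{DZw20} S.~Dyatlov and M.~Zworski, \emph{Fractal uncertainty for transfer operators}, Int. Math. Res. Not. (2020).

\bibitem[FT13]{FT13} F.~Faure and M.~Tsujii, \emph{Band structure of the Ruelle spectrum of contact Anosov flows}, C. R. Math. Acad. Sci. Paris \textbf{351} (2013).

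\bibitem[GLW26]{GLW26} Y.~Guedes Bonthonneau, T.~Lefeuvre, and T.~Weich, \emph{The spectrum of Anosov representations}, arXiv:2603.24519.

\bibitem[GLZ04]{GLZ04} L.~Guillop\'e, K.~Lin, and M.~Zworski, \emph{The Selberg zeta function for convex co-compact Schottky groups}, Comm. Math. Phys. \textbf{245} (2004).

\bibitem[Hoc14]{Hoc14} M.~Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. (2) \textbf{180} (2014).

\bibitem[Hub61]{Hub61} H.~Huber, \emph{Zur analytischen Theorie hyperbolischer Raumformen und Bewegungsgruppen II}, Math. Ann. \textbf{142} (1961).

\bibitem[JN12]{JN12} D.~Jakobson and F.~Naud, \emph{On the critical line of convex co-compact hyperbolic surfaces}, Geom. Funct. Anal. \textbf{22} (2012).

\bibitem[Nau05]{Nau05} F.~Naud, \emph{Expanding maps on Cantor sets and analytic continuation of zeta functions}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{38} (2005).

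\bibitem[PS24]{PS24} M.~Pollicott and R.~Sharp, \emph{Zeta functions in higher Teichm\"uller theory}, Math. Z. \textbf{306} (2024).

\bibitem[PV22]{PV22} M.~Pollicott and P.~Vytnova, \emph{The Bowen--Series coding and zeros of zeta functions}, arXiv:2204.08203.

\bibitem[PSW21]{PSW21} B.~Pozzetti, A.~Sambarino, and A.~Wienhard, \emph{Conformality for a robust class of non-conformal attractors}, J. Reine Angew. Math. \textbf{774} (2021).

\bibitem[PSW23]{PSW23} B.~Pozzetti, A.~Sambarino, and A.~Wienhard, \emph{Anosov representations with Lipschitz limit set}, Geom. Topol. \textbf{27} (2023); arXiv:1910.06627.

\bibitem[Qui02]{Qui02} J.-F.~Quint, \emph{Divergence exponentielle des sous-groupes discrets en rang sup\'erieur}, Comment. Math. Helv. \textbf{77} (2002).

\bibitem[RS20]{RS20} E.~Rossi and P.~Shmerkin, \emph{On measures that improve $L^q$ dimension under convolution}, Rev. Mat. Iberoam. \textbf{36} (2020).

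\bibitem[Rue76]{Rue76} D.~Ruelle, \emph{Zeta-functions for expanding maps and Anosov flows}, Invent. Math. \textbf{34} (1976).

\bibitem[Sam14]{Sam14} A.~Sambarino, \emph{Quantitative properties of convex representations}, Comment. Math. Helv. \textbf{89} (2014).

\bibitem[Ser86]{Ser86} C.~Series, \emph{Geometrical Markov coding of geodesics on surfaces of constant negative curvature}, Ergodic Theory Dynam. Systems \textbf{6} (1986).

\bibitem[Shm19]{Shm19} P.~Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. (2) \textbf{189} (2019).

\bibitem[Soa26]{Soa26} L.~Soares, \emph{Resonance counting and spectral gaps for hyperbolic surfaces via Fourier decay}, arXiv:2610.17276.

\bibitem[Sto11]{Sto11} L.~Stoyanov, \emph{Spectra of Ruelle transfer operators for Axiom A flows}, Nonlinearity \textbf{24} (2011).

\bibitem[ZZ19]{ZZ19} T.~Zhang and A.~Zimmer, \emph{Regularity of limit sets of Anosov representations}, arXiv:1903.11021.

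\end{thebibliography}

\end{document}
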